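\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{ImpCor}[Thm]{Corollary}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Rem}[Prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Res}{\mathcal{C}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\del}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}

\title[Filled-in invariant graphs]{Non-uniformly hyperbolic invariant graphs over rotations are filled in}
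\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider skew products $(x+\al,g_x(t))$ over an irrational rotation, and invariant graphs that attract in the fibre direction on average but not uniformly (strange non-chaotic attractors). We prove that such a graph has no jumps, so that its closure meets every fibre in a connected set. This holds for the projective action of every analytic one-frequency cocycle with simple top Lyapunov exponent, at every irrational frequency. It also holds for smooth nonlinear families of circle diffeomorphisms with any number of Diophantine frequencies, for almost every forcing term and all parameters at once, provided that the other ergodic measures on the closure have fibre exponents bounded below by a positive constant. With circle fibres it follows that the graph is as smooth as the dynamics, or fills a pinched strip, or is dense in the whole space. In these two settings this answers a question of Herman and proves the box dimension conjecture of Ding, Grebogi and Ott, with no large parameter.
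\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}

Let $T:X\to X$ preserve a probability measure $m$, and let $g_x$, $x\in X$, be diffeomorphisms of a manifold $Y$. An \emph{invariant graph} of the skew product
\begin{equation}\label{skew}
F(x,t)=(Tx,g_x(t))
\end{equation}
is a measurable function $u:X\to Y$ such that $u(Tx)=g_x(u(x))$ almost everywhere. If the fibre maps contract or expand uniformly, then $u$ is continuous. Over an expanding or hyperbolic base there is then a detailed theory, modelled on the Weierstrass function: under suitable hypotheses the graph is either smooth, or a fractal whose dimension solves a Bowen equation \cite{Bedford,HNW,RenShen,LPTX}.

Much less is known when the fibres are hyperbolic only on average. In general $u$ is then just measurable \cite{Stark,HNW}, and the first problem is to say what it looks like. Walkden and Withers \cite{WW} treat skew products over Markov maps whose fibre maps compose to the identity along finitely many periodic orbits. They show that $u$ is either as smooth as the dynamics or discontinuous on a dense set. In the second case they attach a vertical segment at each discontinuity and find the box dimension of the resulting \emph{quasi-graph}, a relative of the bony attractors of \cite{Kudryashov}. These segments are part of the definition. One would like to know whether a non-uniformly hyperbolic graph fills such segments by itself, or whether it can jump across them.

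This question is oldest, and has received most attention, when $T$ is an irrational rotation, so that there are no periodic orbits to work with. The basic example is the Harper map
\[
F(x,t)=\bigl(x+\al,\ E-2\la\cos 2\pi x-1/t\bigr),\qquad t\in\RR\cup\{\infty\},
\]
where $\la>1$ and $E$ lies in the spectrum of the almost Mathieu operator. It has an attracting graph $u$ and a repelling graph $s$. Neither is continuous, and both lie in the unique minimal set \cite{Herman,Johnson82}. Herman \cite[\S4.14]{Herman} asked whether the minimal sets that arise in this way are \emph{filled in}, that is, whether they contain a whole arc between $u(x)$ and $s(x)$. Graphs like $u$ are now called \emph{strange non-chaotic attractors} \cite{GOPY}. Ding, Grebogi and Ott \cite{DGO} conjectured that they have box dimension $2$ and information dimension $1$.

The positive results known to us for this problem are perturbative. For large coupling, Diophantine frequency and non-degenerate potentials, Bjerkl\"ov answered Herman's question at the bottom of the spectrum \cite{Bj07} and proved minimality at many other energies \cite{Bj05,Bj15}. Related multiscale arguments, again with a large parameter, apply to pinched skew products \cite{J07,GJ}, to forced circle maps \cite{J09}, and to a class of non-smooth saddle-node bifurcations \cite{FGJ}. (Cocycles not homotopic to a constant are studied in \cite{AK}.) For a general $\mathrm{SL}_2(\RR)$-cocycle, B\'eguin, Crovisier, J\"ager and Le Roux \cite{BCJL} show that a proper minimal set is a finite union of curves or has at most two points in a generic fibre. This leaves open the possibility of jumps, and for forced homeomorphisms they construct minimal Cantor sets.

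In this paper we exclude jumps with no large parameter and no condition on the shape of the forcing. We do so for all analytic one-frequency linear cocycles, and for typical smooth nonlinear systems. In both cases we obtain a dichotomy of the same shape as that of \cite{WW}, but now the vertical segments belong to the closure of the graph and have positive total volume.

\subsection{Results}

From now on $X=\TT^\nu$ with the supremum metric, $m$ is Lebesgue measure, and $Tx=x+\al$ is ergodic. For an invariant graph $u$, let $m_u$ be the image of $m$ under $x\mapsto(x,u(x))$ and let $U$ be its support. Thus $U$ is the closure of the graph, once a suitable null set is discarded. Write $R(B)$ for the essential range of $u$ on a set $B\subset X$. The fibre of $U$ over $x$ is
\[
U_x=\bigcap_{r>0}R(B(x,r)).
\]

\begin{Def}
We say that $u$ \emph{has no jumps} if $R(B)$ is connected for every open ball $B$ of radius less than $1/2$.
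\end{Def}

Our fibres are compact, and a nested intersection of compact connected sets is connected. So if $u$ has no jumps, then \emph{every} fibre $U_x$ is connected.

Our first result concerns linear cocycles. Let $\mathbb K=\RR$ or $\CC$, and let $A:\TT\to\mathrm{GL}_d(\mathbb K)$ have Lyapunov exponents $L_1\geq\dots\geq L_d$ over $T$. If $L_1>L_2$, then the top Oseledets line $u(x)$ is an attracting invariant graph for the action $g_x$ of $A(x)$ on projective space.

\begin{Thm}\label{analytic thm}
Let $\al\in\TT$ be irrational and let $A:\TT\to\mathrm{GL}_d(\mathbb K)$ be real-analytic with $L_1>L_2$. Then $u$ has no jumps. Moreover, either:
\begin{enumerate}
\item $u$ agrees almost everywhere with a real-analytic function; or
\item for almost every $x$, the connected set $U_x$ has more than one point.
\end{enumerate}
\end{Thm}

By taking exterior powers, the same holds for the sum of the top $k$ Oseledets directions whenever $L_k>L_{k+1}$.

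We next allow nonlinear fibre maps and several frequencies. Let $Y=\TT$ and let the $g_x$ preserve orientation. We write $\del F^j$ for the derivative of $F^j$ in the fibre direction, and call $\int\log\del F\,d\mu$ the \emph{fibre exponent} of an invariant measure $\mu$.

\begin{Def}
An invariant graph $u$ is a \emph{simple attractor} if, for some $\la_0>0$, the fibre exponent of $m_u$ is at most $-\la_0$ and that of every other ergodic measure on $U$ is at least $\la_0$.
\end{Def}

In \S\ref{family} we give examples, and we define a compactly supported probability measure $\Prob$ on $C^\infty(X,\RR)$. Let $p\geq0$ and let $f:[0,1]^p\times X\times\TT\to\TT$ be a $C^2$ map such that each $f(\tau,x,\cdot)$ is an orientation-preserving diffeomorphism. Put
\[
F_{\tau,\varphi}(x,t)=\bigl(x+\al,\ f(\tau,x,t)+\varphi(x)\bigr).
\]

\begin{Thm}\label{typical thm}
Let $\al\in\TT^\nu$ be Diophantine. For $\Prob$-almost every $\varphi$ and for every $\tau\in[0,1]^p$, each simple attractor of $F_{\tau,\varphi}$ has no jumps.
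\end{Thm}

Any given forcing term can be absorbed into $f$, so the conclusion is prevalent in the sense of \cite{HSY}. It matters that it holds for every $\tau$, because strange attractors often occur only at bifurcation values.

For circle fibres, the absence of jumps determines the shape of $U$.

\begin{Thm}\label{structure thm}
Let $F$ be a $C^r$ skew product with circle fibres, $2\leq r\leq\infty$, and let $u$ be a simple attractor with no jumps. Then $U$ is a minimal set, and exactly one of the following holds:
\begin{enumerate}
\item $U$ is the graph of a $C^r$ function;
\item $U$ is a \emph{pinched strip}: every $U_x$ is a point or a closed arc, it is a point for a residual set of $x$, and for almost every $x$ it is a non-degenerate arc whose end-points form two invariant graphs;
\item $U=X\times\TT$.
\end{enumerate}
\end{Thm}

This gives the answers to the two problems above.

\begin{ImpCor}\label{herman cor}
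Suppose that either:
\begin{enumerate}
\item[(a)] $F$ is the projective action of a real-analytic $\mathrm{SL}_2(\RR)$-cocycle over an irrational rotation of $\TT$ that has positive exponent and is not uniformly hyperbolic, and $u,s$ are its Oseledets graphs; or
\item[(b)] $F=F_{\tau,\varphi}$ is as in Theorem~\ref{typical thm}, and $u$ is a simple attractor that does not agree almost everywhere with a continuous function.
\end{enumerate}
Then $U$ has positive volume. The graph of $u$ has box dimension $\nu+1$, whereas $m_u$ has pointwise dimension $\nu$ almost everywhere. In case \textup{(a)}, either $F$ is minimal, or $U$ is the only minimal set and $U_x$ is, for almost every $x$, an arc with end-points $u(x)$ and $s(x)$.
\end{ImpCor}

For Schr\"odinger cocycles we can decide which alternative occurs, apart from countably many energies. Let $V:\TT\to\RR$ be real-analytic. Let $\Sigma$ and $\mathcal N$ be the spectrum and the integrated density of states of the operators $\psi_n\mapsto\psi_{n+1}+\psi_{n-1}+V(x+n\al)\psi_n$. Let $F_E(x,t)=(x+\al,E-V(x)-1/t)$, and let $L(E)$ be the Lyapunov exponent. By a \emph{gap} we mean a component of $\RR\setminus\Sigma$.

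\begin{ImpCor}\label{schrodinger cor}
Let $\al$ be irrational, $E\in\Sigma$ and $L(E)>0$.
\begin{enumerate}
\item If $E$ is an end-point of a gap, then the minimal set of $F_E$ is a pinched strip bounded by $u$ and $s$.
\item If $\mathcal N(E)\notin\ZZ+\al\ZZ$, then $F_E$ is minimal.
\end{enumerate}
In particular, for every irrational $\al$, every $\la>1$ and every $E\in\Sigma$, the Harper map is minimal if and only if $E$ is not an end-point of a gap.
\end{ImpCor}

The proofs of Theorems \ref{analytic thm} and \ref{typical thm} are independent. For Theorem~\ref{analytic thm}, we approximate $u$ outside a set of measure $e^{-cn}$ by functions built from $n$-step products. A jump would force these functions to have $H^{1/2}$-energy of order $n$ on arbitrarily short intervals. But the energy is controlled by a Riesz measure that the rotation spreads evenly, so an interval of length $r$ receives only $O(rn)$. The approximation uses the large deviation and avalanche methods of \cite{BGold,GS,BJ}. The lower bound for the energy is a quantitative form of the fact that an integer-valued $H^{1/2}$ function is constant \cite{BBM}.

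For Theorem~\ref{typical thm}, we study the times at which an orbit passes from contraction to expansion. These play the part of the critical points of \cite{Young,Bj05}. Random perturbations at all scales, in the spirit of \cite{Tsujii}, make such times sparse along every orbit. An estimate for truncated variation (a notion from \cite{Loch}) then replaces the usual induction on scales, and this is why no large parameter is needed.

\subsection{The family of skew products}\label{family}

We call $\al\in\TT^\nu$ \emph{Diophantine} if $\dist(k\cdot\al,\ZZ)\geq c|k|^{-\sigma}$ for some $c,\sigma>0$ and all $k\in\ZZ^\nu\setminus\{0\}$. We use only that $T$ is then ergodic and that
\begin{equation}\label{dioph}
d(j\al,0)\geq c|j|^{-\sigma}\qquad(j\neq0).
\end{equation}

Fix a smooth $\beta:\RR^\nu\to[0,1]$ that equals $1$ on $[-1,1]^\nu$ and is supported in $[-2,2]^\nu$. Let $\Gamma_J=2^{-J}\ZZ^\nu/\ZZ^\nu$. The measure $\Prob$ is the law of
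\begin{equation}\label{forcing}
\varphi(x)=\sum_{J\geq3}2^{-J^2}\sum_{y\in\Gamma_J}\omega_{J,y}\,\beta\bigl(2^J(x-y)\bigr),
\end{equation}
where the $\omega_{J,y}$ are independent and uniformly distributed in $[-1,1]$. The series converges in $C^\infty$, uniformly in $\omega$.

\begin{Rem}\label{examples}
The standard examples are simple attractors. The projective action of an $\mathrm{SL}_2(\RR)$-cocycle with exponent $L>0$ has exactly two ergodic measures, $m_u$ and $m_s$, with fibre exponents $-2L$ and $2L$. Monotone interval maps, which we may extend to the circle, give further examples. Suppose that they are strictly concave and have two distinct invariant graphs, as at a non-smooth saddle-node bifurcation. Then these graphs carry the only ergodic measures, and the upper and lower graphs have negative and positive exponent respectively \cite{AJ}.
\end{Rem}

Throughout, $C$ and $c$ denote positive constants that may change from line to line.

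\section{Properties of analytic cocycles}

In this section and the next, $\al$ and $A$ are as in Theorem~\ref{analytic thm}. Multiplying $A$ by a scalar, we may assume that $L_1=0$. Put $\ga=-L_2>0$. Extend $A$ holomorphically to a strip $\TT_{2\rho}=\{z\in\CC/\ZZ:|\operatorname{Im}z|<2\rho\}$ on which $A$, $A^{-1}$ and $A'$ are bounded. We use the Hilbert--Schmidt norm, and write $s_1\geq s_2$ for the two largest singular values of a matrix. Let
\[
M_n(z)=A(z-\al)A(z-2\al)\cdots A(z-n\al),\qquad v_n(z)=\tfrac1n\log\|M_n(z)\|.
\]
Each $v_n$ is smooth and subharmonic, and $\int_\TT v_n\,dm\geq L_1=0$ by subadditivity. Since $A$ and $A^{-1}$ are bounded,
\begin{equation}\label{vn}
|v_n|\leq C,\qquad |v_n(z+\al)-v_n(z)|\leq\frac Cn,\qquad |v_{n'}-v_n|\leq C\,\frac{n'-n}{n}\quad(n'\geq n).
\end{equation}
Over a uniquely ergodic map the upper bound in the subadditive ergodic theorem is uniform \cite{Furman}. Hence, for each $\ka>0$ and all real $x$,
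\begin{equation}\label{furman}
\|M_n(x)\|\leq C_\ka e^{\ka n},\qquad (s_1s_2)(M_n(x))\leq C_\ka e^{-(\ga-\ka)n}.
\end{equation}

For a non-zero matrix $M$, let $\Pi(M)=MM^*/\|M\|^2$. This is unchanged when $M$ is multiplied by a scalar, and
\begin{equation}\label{pi lip}
\|\Pi(M)-\Pi(M')\|\leq4\|M-M'\|/\|M\|.
\end{equation}
If $M$ has rank one, then $\Pi(M)$ is the orthogonal projection onto its image. We identify a line with the projection onto it, and set $P_n=\Pi\circ M_n$. By the Oseledets theorem, $P_n(x)\to u(x)$ almost everywhere. Our aim is a rate for this convergence. A \emph{denominator} will mean the denominator of a continued fraction convergent of $\al$.

The next two lemmas are versions of known results \cite{BJ,GS}. We prove them in the form that we need.

\begin{Lem}\label{ldt}
For each $\de>0$ there exist $K\in\NN$ and $c>0$ such that $m\{v_n<-\de\}\leq e^{-cq}$ for every large denominator $q$ and every $n\geq Kq$.
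\end{Lem}

\begin{proof}
Let $G_\zeta(z)=\log|e^{2\pi iz}-e^{2\pi i\zeta}|$. As $|v_n|\leq C$, the Riesz measure $\mu$ of $v_n$ on $\overline{\TT_\rho}$ has mass at most a constant $C_1$. The function $v_n-\int G_\zeta\,d\mu(\zeta)$ is harmonic on $\TT_\rho$ with bounded $L^1$ norm, so its derivative on $\TT$ is bounded independently of $n$.

On $\TT$, the function $G_\zeta$ is unimodal and satisfies $\log d(x,\operatorname{Re}\zeta)-C\leq G_\zeta(x)\leq C$. So $\max(G_\zeta,-2\log q)$ has variation at most $C\log q$. The points $x+j\al$, $0\leq j<q$, are $1/(2q)$-separated, so for large $q$ this truncation changes the value at no more than one of them. Put $W_\zeta(x)=\max_{0\leq j<q}\max(-G_\zeta(x+j\al),0)$. The Denjoy--Koksma inequality gives
\[
\sum_{j<q}G_\zeta(x+j\al)\geq q\int G_\zeta\,dm-C\log q-W_\zeta(x).
\]
Integrate in $\zeta$, apply Denjoy--Koksma to the harmonic part, and use $\int v_n\,dm\geq0$. With $W=\int W_\zeta\,d\mu(\zeta)$, we obtain from \eqref{vn} that
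\[
v_n(x)\geq\frac1q\sum_{j<q}v_n(x+j\al)-\frac{Cq}n\geq-\frac{C\log q+W(x)}q-\frac CK.
\]
So if $K$ and then $q$ are large, $v_n(x)<-\de$ implies $W(x)>\de q/2$. Now $\int e^{W_\zeta/2}\,dm\leq Cq$, and so $\int e^{W/(2C_1)}\,dm\leq Cq$ by Jensen's inequality. Markov's inequality completes the proof.
\end{proof}

\begin{Lem}\label{avalanche}
Let $a$ be large in terms of $d$, and let $J\geq2$. Suppose that $B_1,\dots,B_J$ satisfy $\|B_j\|\leq a$ and $(s_1s_2)(B_j)\leq a^{-18}$ for all $j$, and $\|B_jB_{j+1}\|\geq a^{-3}$ for $j<J$. Then $\|B_1\cdots B_J\|\geq a^{-5J}$.
\end{Lem}

\begin{proof}
Let $Z_j=B_1\cdots B_j$ and $Z_0=I$. We show by induction that $\|Z_j\|\geq a^{-5}\|Z_{j-1}\|$. Since every $\|B_j\|\geq a^{-4}$, this holds for $j=1$. For the same reason, the singular value decomposition gives $B_j=R+S$, where $R$ has rank one, $\|R\|\leq a$ and $\|S\|\leq a^{-13}$. If the claim holds for some $j<J$, then $\|Z_{j-1}R\|\geq\frac12\|Z_j\|$. Also $\|RB_{j+1}\|\geq\frac12a^{-3}$. As $R$ has rank one,
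\[
\|Z_{j-1}RB_{j+1}\|=\|Z_{j-1}R\|\,\|RB_{j+1}\|/\|R\|\geq\tfrac14a^{-4}\|Z_j\|.
\]
Therefore $\|Z_{j+1}\|\geq\frac14a^{-4}\|Z_j\|-a^{-12}\|Z_{j-1}\|\geq a^{-5}\|Z_j\|$.
\end{proof}

\begin{Prop}\label{approx}
There exist $K\in\NN$ and $c>0$ such that, for every large denominator $q$,
\[
m\bigl\{x:\|P_{Kq}(x)-u(x)\|>e^{-cq}\bigr\}\leq e^{-cq}.
\]
\end{Prop}

\begin{proof}
Let $\ka=\ga/6$ and $\de=\ka/10$, and let $K$ be given by Lemma~\ref{ldt}.

Suppose that $v_n(x)\geq-\ka$. By \eqref{furman}, $M_n(x)=R+S$, where $R$ has rank one and $\|S\|\leq Ce^{-\ga n/2}\|M_n(x)\|$. Now $M_{n+1}(x)=RB+SB$ with $B$ and $B^{-1}$ bounded, and $\Pi(RB)=\Pi(R)$. So \eqref{pi lip} gives $\|P_{n+1}(x)-P_n(x)\|\leq Ce^{-\ga n/2}$. It therefore suffices to prove that, outside a set of measure $e^{-cq}$, we have $v_n\geq-\ka$ for all $n\geq Kq$. By summing over denominators, this follows from
\begin{equation}\label{one range}
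m\{x:v_n(x)<-\ka\text{ for some }n\in[Kq,Kq']\}\leq e^{-cq},
\end{equation}
where $q<q'$ are consecutive large denominators.

Consider any range $[n_1,n_2]$ with $n_1\geq Kq$. By the last inequality in \eqref{vn}, we have $v_n\geq-\ka$ throughout this range as soon as $v_n\geq-\de$ for $C(1+\log(n_2/n_1))$ suitable values of $n$. Let $\Lambda$ be a large constant. Lemma~\ref{ldt} now deals with $n\leq q^2$ and with $n\geq q'e^{-\Lambda q}$, since only $O(q)$ values of $n$ are needed.

There remains the range $q^2\leq n\leq q'e^{-\Lambda q}$, in which the rotation is almost periodic with period $q$. Put $\ell=Kq$. By Lemma~\ref{ldt} we may assume that $v_{2\ell}(x)\geq-\de$. Let $J=\lfloor n/\ell\rfloor$, $a=e^{\de\ell}$ and $B_j=M_\ell(x-(j-1)\ell\al)$. For $j\leq J$ we have $d(j\ell\al,0)\leq JK/q'\leq e^{-\Lambda q}$. The Lipschitz constant of $M_{2\ell}$ is at most $e^{C\ell}$. So, if $\Lambda$ is large enough,
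\[
\|B_jB_{j+1}\|=\|M_{2\ell}(x-(j-1)\ell\al)\|\geq\tfrac12\|M_{2\ell}(x)\|\geq a^{-3}.
\]
The other hypotheses of Lemma~\ref{avalanche} follow from \eqref{furman}. Hence $v_{J\ell}(x)\geq-5\de$, and $v_n(x)\geq-5\de-C/J\geq-\ka$. This proves \eqref{one range}.
\end{proof}

\section{Proof of Theorem \ref{analytic thm}}

We first show that the Dirichlet energy of $P_n$ is evenly spread around the circle.

\begin{Lem}\label{energy}
There is a constant $C$ such that, for every interval $I\subset\TT$ of length $r\leq\min(\rho,1/4)$,
\[
\limsup_{n\to\infty}\frac1n\iint_{I\times[0,r]}\|\nabla P_n(x+iy)\|^2\,dx\,dy\leq Cr.
\]
\end{Lem}

\begin{proof}
At a given point, write $M_n'=\xi M_n+w$ with $\xi\in\CC$ and $w\perp M_n$. As $M_n$ is holomorphic, $\Delta\log\|M_n\|=2\|w\|^2/\|M_n\|^2$. By \eqref{pi lip} and the invariance of $\Pi$ under scalars, each directional derivative of $P_n$ has norm at most $4\|w\|/\|M_n\|$. Hence
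\[
\|\nabla P_n\|^2\leq16\,n\,\Delta v_n.
\]
Choose a smooth function $\phi\geq\mathbf 1_I$ on $\TT$ with $\int\phi\,dm\leq2r$. Choose a smooth $\theta(y)\geq0$ that equals $1$ on $[-\rho,\rho]$ and is supported in $(-2\rho,2\rho)$. Then
\[
\iint\phi(x)\theta(y)\,\Delta v_n=\iint v_n\,\Delta(\phi\theta).
\]
By \eqref{vn}, replacing $\phi(x)$ by $\phi(x+j\al)$ changes this quantity by $o(1)$ as $n\to\infty$, for each fixed $j$. By unique ergodicity there is $J$ with $\frac1J\sum_{j<J}\phi(x+j\al)\leq3r$ for all $x$. Since $\Delta v_n\geq0$, averaging over $j<J$ gives
\[
\limsup_{n\to\infty}\iint\phi\theta\,\Delta v_n\leq3r\sup_n\iint v_n\,\theta''\leq Cr.\qedhere
\]
\end{proof}

We also need the trace inequality: for a real Lipschitz function $g$ on the square $I\times[0,r]$,
\begin{equation}\label{trace}
\int_I\int_I\frac{|g(x,0)-g(x',0)|^2}{|x-x'|^2}\,dx\,dx'\leq C\iint_{I\times[0,r]}|\nabla g|^2.
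\end{equation}
On the unit square this follows from the trace theorem $H^1\to H^{1/2}$ and Poincar\'e's inequality. Both sides are invariant under scaling, so $C$ is absolute.

\begin{proof}[Proof of Theorem \ref{analytic thm}]
Suppose that, for some open interval $I_0$, the set $R(I_0)$ is the union of two disjoint non-empty compact sets $R_0$ and $R_1$. Choose a real Lipschitz function $\psi$ on the space of matrices that equals $0$ near $R_0$ and $1$ near $R_1$. Then $\chi=\psi\circ u$ takes only the values $0$ and $1$ almost everywhere on $I_0$, and takes each on a set of positive measure. As $I_0$ is connected, it contains arbitrarily short open intervals $I$ on which the same is true. Fix one, of length $r$.

Choose Lebesgue points $a<b$ of $\chi$ in $I$ with $\chi(a)\neq\chi(b)$. As $h\downarrow0$,
\[
\frac1h\int_a^b\bigl(\chi(x+h)-\chi(x)\bigr)\,dx=\frac1h\int_b^{b+h}\chi-\frac1h\int_a^{a+h}\chi\longrightarrow\pm1.
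\]
So there is $h_0>0$, with $b+h_0\in I$, such that $\int_a^b|\chi(x+h)-\chi(x)|\,dx\geq h/2$ for $0<h\leq h_0$.

Let $K$ and $c$ be as in Proposition~\ref{approx}, let $q$ be a large denominator, and put $g=\psi\circ P_{Kq}$. Then $g=\chi$ on $I$ outside a set of measure $e^{-cq}$. For $e^{-cq/2}\leq h\leq h_0$ we therefore have
\[
\int_a^b|g(x+h)-g(x)|^2\,dx\geq h/2-2e^{-cq}\geq h/4.
\]
Divide by $h^2$ and integrate over this range of $h$. The left-hand side of \eqref{trace} is then at least $cq/8-O(1)$. By Lemma~\ref{energy}, the right-hand side is at most $C\Lip(\psi)^2Kq\,(r+o(1))$. Letting $q\to\infty$ gives
\[
c/8\leq C\Lip(\psi)^2Kr.
\]
None of $c$, $C$, $K$, $\psi$ depends on $I$, and $r$ is arbitrarily small. This contradiction shows that $u$ has no jumps.

The set of $x$ for which $U_x$ is a point is invariant, so it has measure $0$ or $1$. In the first case we have (2). In the second, $m_u$ is the only invariant measure on $U$. The growth rate of vectors in the directions of $U$ then converges to $L_1=0$ uniformly. As $U$ meets every fibre, $\liminf_n\min_xv_n(x)\geq0$. By \eqref{furman}, the ratio $s_2/s_1$ for $M_n(x)$ decays exponentially, uniformly in $x$. So the cocycle has a dominated splitting \cite{BGour}. The bundles of a dominated splitting of an analytic cocycle over a rotation are analytic \cite[\S6]{AJS}, and we have (1).
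\end{proof}

\section{Resonances for typical forcing}

In this section and the next, $F=F_{\tau,\varphi}$ is as in Theorem~\ref{typical thm}. Constants in this section are uniform in $\tau$ and in the coefficients in \eqref{forcing}.

The \emph{profile} of a point $z$ is the sequence $S_j=S_j(z)=\log\del F^j(z)$, $j\in\ZZ$. There is a constant $b$ with $|S_{j+1}-S_j|\leq b$. A pair of times $i<j$ is a \emph{rise of height $h$} if $S_j\geq S_i+h$, and a \emph{fall of height $h$} if $S_j\leq S_i-h$.

\begin{Def}
An \emph{$h$-valley} with bottom $i$ is an interval of times $[i^-,i^+]$ containing $i$ such that
\[
S_{i^\pm}\geq S_i+h\qquad\text{and}\qquad S_i\leq S_j<S_i+h\quad(i^-<j<i^+).
\]
The \emph{resonant set} $\Res_{h,\ell}$ consists of those $x\in X$ for which some point $(x,t)$ has an $h$-valley of length at most $\ell$ with bottom $0$.
\end{Def}

If a fall of height $h$ is followed by a rise of height $h$, then the interval that they span contains an $h$-valley. To find it, start where $S$ is least on this interval and move outwards in both directions.

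\begin{Prop}\label{sparse}
Let $k=8(\nu+p)+2$. For $\Prob$-almost every $\varphi$ and every $Q\in\NN$, the following hold for all large integers $h$, all $\tau$, and $\ell\in\{h^2,h^4\}$.
\begin{enumerate}
\item There do not exist $x\in X$ and integers $j_1,\dots,j_k\in[0,h^Q]$, pairwise more than $2\ell$ apart, such that every $x-j_i\al$ lies within $e^{-4h}$ of $\Res_{h,\ell}$.
\item $m(\Res_{h,\ell})\leq\exp(-h^{1/4})$.
\end{enumerate}
\end{Prop}

\begin{proof}
For $x\in X$ let
\[
V^\pm(x)=\Bigl\{t:\max_{1\leq j\leq\ell}S_{\pm j}(x,t)\geq h-1\Bigr\},
\]
and let $\Res'$ be the set of $x$ for which $V^+(x)$ meets $V^-(x)$. We show the dependence on $\tau$ when it is needed.

\emph{Step 1: if $x\in\Res_{h,\ell}(\tau)$ and $(x',\tau')$ is within $e^{-3h}$ of $(x,\tau)$, then $x'\in\Res'(\tau')$.}
Let $(x,t)$ have the valley $[i^-,i^+]$. Compare its orbit with that of $(x',t)$ for the parameter $\tau'$, and let $\de_j$ be the distance between their fibre coordinates at time $j$. Then $\de_0=0$ and
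\[
\de_{j+1}\leq e^{S_{j+1}-S_j}\de_j+C\de_j^2+Ce^{-3h}.
\]
On the valley, $0\leq S_j\leq h+b$. So for $0\leq j\leq i^+$ we have
\[
\de_j\leq Ce^h\sum_{i<j}(\de_i^2+e^{-3h}),
\]
and induction gives $\de_j\leq Ch^4e^{-2h}\leq e^{-3h/2}$. The two profiles therefore differ by at most $1$ at time $i^+$. The same argument applies to $F^{-1}$ and $i^-$.

\emph{Step 2: a probability estimate.}
Cut the fibre over $x$ at each point whose $j$th iterate, for some $0\leq j\leq\ell$, has fibre coordinate in $\ell^{-1}\ZZ$. This gives at most $\ell(\ell+1)$ intervals. The first $\ell$ iterates of each interval have length at most $1/\ell$, so these iterates have uniformly bounded distortion. Hence each interval that meets $V^+(x)$ has length at most $Ce^{-h}$. Similarly, $V^-(x)$ is covered by $\ell(\ell+1)$ intervals of length $Ce^{-h}$.

These two sets depend on $\varphi$ only through the values $\varphi(x+j\al)$, $|j|\leq\ell$. Changing the single value $\varphi(x-\al)$ translates $V^-(x)$ and leaves $V^+(x)$ fixed. So, given the other values, the set of values of $\varphi(x-\al)$ modulo $1$ for which $x\in\Res'$ has measure at most $C\ell^4e^{-h}$.

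Let $J=\lceil h^{1/3}\rceil$. Call $(x_1,\dots,x_k)$ \emph{separated} if the points $x_i+j\al$, for $1\leq i\leq k$ and $|j|\leq\ell$, are pairwise more than $2^{3-J}$ apart. For such a tuple choose $y_i\in\Gamma_J$ within $2^{-J}$ of $x_i-\al$. The coefficient $\omega_{J,y_i}$ contributes $2^{-J^2}\omega_{J,y_i}$ to $\varphi(x_i-\al)$, and nothing to the value of $\varphi$ at any of the other points. Condition on all coefficients except these $k$. The events $x_i\in\Res'$ become independent, and each has probability at most $Ch^{16}2^{J^2}e^{-h}\leq e^{-h/2}$. Thus, for fixed $\tau$ and a fixed separated tuple,
\begin{equation}\label{k events}
\Prob(x_1,\dots,x_k\in\Res')\leq e^{-kh/2}.
\end{equation}

\emph{Step 3: conclusion.}
Fix $e^{-4h}$-dense subsets of $X$ and of $[0,1]^p$, with at most $Ce^{4\nu h}$ and $Ce^{4ph}$ points.

Suppose that (1) fails. By Step 1 there are $x'$ and $\tau'$ in these sets with $x'-j_i\al\in\Res'(\tau')$ for all $i$. By \eqref{dioph}, this tuple is separated when $h$ is large. So by \eqref{k events}, (1) fails with probability at most $Ch^{Qk}e^{4(\nu+p)h-kh/2}=Ch^{Qk}e^{-h}$.

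Suppose that (2) fails. Then $m(\Res'(\tau'))>\exp(-h^{1/4})$ for some $\tau'$ in the finite set. Choose $x_1,\dots,x_k\in\Res'(\tau')$ one at a time. At each step, the requirement of separation excludes a set of measure at most $Ch^42^{-J}\leq\frac12\exp(-h^{1/4})$. So the separated tuples in $\Res'(\tau')^k$ have measure at least $2^{-k}\exp(-kh^{1/4})$. By \eqref{k events}, the expectation of this measure is at most $e^{-kh/2}$. Hence (2) fails with probability at most $C\exp(4ph-kh/2+kh^{1/4})$.

Both bounds are summable in $h$, and the Borel--Cantelli lemma applies.
\end{proof}

\section{Proof of Theorem \ref{typical thm}}

Fix $\varphi$ as in Proposition~\ref{sparse}, a parameter $\tau$, and a simple attractor $u$. The rest of the argument is deterministic. All heights are integers.

\subsection{Profiles have no long flat stretches}

For a segment of an orbit, of length $N$, define the \emph{truncated variation}
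\[
\mathcal V_h=\max\sum_i\bigl(|S_{b_i}-S_{a_i}|-h\bigr).
\]
The maximum is over all families, possibly empty, of non-overlapping intervals $[a_i,b_i]$ in the segment. Averaging over the $D$ ways of cutting the segment into blocks of length $D$ gives
\begin{equation}\label{V lower}
\mathcal V_h\geq\frac1D\sum_j\bigl(|S_{j+D}-S_j|-h\bigr),
\end{equation}
where $j$ runs over the times for which $[j,j+D]$ lies in the segment.

Take a maximising family with as few intervals as possible, and call it \emph{optimal}. Each of its increments exceeds $h$ in absolute value. Moreover, the increments alternate in sign. Indeed, suppose that two consecutive increments have the same sign. If $S$ moves the other way by more than $h$ across the gap between them, then adding this gap to the family increases the sum. If not, then merging the two intervals does not decrease the sum.

\begin{Lem}\label{variation}
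There exist $h_0$ and $C_2$ such that the following hold for every segment of length $N$ of an orbit in $U$.
\begin{enumerate}
\item If $h_0\leq h\leq h'$, then $\mathcal V_h\leq\mathcal V_{h'}+C_2(N/h+h'^3)$.
\item If $h\geq h_0$ and $N\geq C_2h^3$, then the segment contains a rise or a fall of height $h$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Suppose that an optimal family for $\mathcal V_h$ has $n$ intervals. Using it as a competitor for $\mathcal V_{2h}$ gives $\mathcal V_h\leq\mathcal V_{2h}+hn$. As the signs alternate, the segment contains at least $n/2-1$ non-overlapping $h$-valleys. At most $N/h^2$ of them are longer than $h^2$. The bottoms of the others are times at which the orbit lies over $\Res_{h,h^2}$. By Proposition~\ref{sparse}(1), any $h^4$ consecutive times contain at most $k(4h^2+1)$ of these. Hence $n\leq C(N/h^2+h^2)$, and
\[
\mathcal V_h\leq\mathcal V_{2h}+C(N/h+h^3).
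\]
Apply this to $h,2h,4h,\dots$ until the height reaches $h'$, and sum.

(2) Fix $h_1$ so large that (1) holds for $h=h_1$ with the term in $N$ at most $\la_0N/6$. Fix $D\geq4h_1/\la_0$. Every ergodic measure $\mu$ on $U$ satisfies $\int|S_D|\,d\mu\geq|\int S_D\,d\mu|\geq\la_0D$. So $\int|S_D|\,d\mu\geq\la_0D$ for every invariant measure on $U$. As $|S_D|$ is continuous, all of its sufficiently long Birkhoff averages on $U$ are at least $\frac34\la_0D$. By \eqref{V lower}, there is $N_1$ such that $\mathcal V_{h_1}\geq\la_0N/3$ whenever $N\geq N_1$.

If the segment has no rise or fall of height $h\geq h_1$, then $\mathcal V_h=0$. By (1), either $N<N_1$ or $\la_0N/6\leq Ch^3$. The claim follows after enlarging $h_0$ and $C_2$.
\end{proof}

By part (2), every $h$-valley of an orbit in $U$ has length at most $h^4$ when $h$ is large. Writing $\Res_h=\Res_{h,h^4}$, we obtain the following principle for large $h$.
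\begin{equation}\label{principle}
\parbox{0.82\textwidth}{\emph{During an interval of time in which an orbit in $U$ does not lie over $\Res_h$, no fall of height $h$ is followed by a rise of height $h$.}}
\end{equation}

\subsection{The graph is nearly constant at suitable scales}

\begin{Lem}\label{falls}
For each large $H$ there is a set $G_H\subset X$, with $m(X\setminus G_H)\leq\exp(-H^{1/5})$, such that for $x\in G_H$ the point $(x,u(x))$ lies in $U$ and has a fall of height $H$ within $[-2H^4,-H^4]$.
\end{Lem}

\begin{proof}
For almost every $x$, the point $(x,u(x))$ lies in $U$ and $S_{-j}/j$ has a positive limit as $j\to\infty$. Let $G_H$ consist of those such $x$ for which $x-j\al\notin\Res_h$ whenever $h\geq H$ and $0\leq j\leq h^5$. The bound on the measure follows from Proposition~\ref{sparse}(2).

Let $x\in G_H$. We show that, for every $h=2^iH$, there is a fall of height $h$ within $[-2h^4,-h^4]$. This holds for large $i$, because of the limit above. Suppose that it holds for $2h$. The fall lies within $[-h^5,-16h^4]$, so by \eqref{principle} there is no rise of height $h$ in $[-16h^4,0]$. By Lemma~\ref{variation}(2), the interval $[-2h^4,-h^4]$ then contains a fall of height $h$. Downward induction completes the proof.
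\end{proof}

The next result holds at \emph{every} point of the base.

\begin{Prop}\label{nearly constant}
For every $x_0\in X$ there is a sequence of radii $r\to0$, and there are sets $G\subset B(x_0,r)$, such that
\[
m(B(x_0,r)\setminus G)=o(r^\nu)\qquad\text{and}\qquad\diam u(G)\to0.
\]
\end{Prop}

\begin{proof}
Let $h$ be large, and put $n_i=h^{4\cdot46^i}$ for $0\leq i<k$. By Proposition~\ref{sparse}(1), one of these numbers, $n$, has the property that $x_0-j\al$ is more than $e^{-4h}$ from $\Res_h$ for all $j\in[n,n^{45}]$. Put
\[
N=n^2,\qquad r=e^{-N},\qquad H=n^{11},\qquad G=G_H\cap B(x_0,r).
\]
Then $m(B(x_0,r)\setminus G)\leq\exp(-n^{11/5})=o(r^\nu)$ as $h\to\infty$.

Let $x\in G$. The profile of $(x,u(x))$ has a fall of height $H\geq h$ within $[-2n^{44},-n^{44}]$. Its orbit does not lie over $\Res_h$ during $[-n^{45},-n]$. So by \eqref{principle},
\begin{equation}\label{no rise}
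\text{there is no rise of height $h$ in the window }\mathcal W=[-n-N,-n].
\end{equation}
Now take any points $x,x'\in G$, depending on $h$, and let $z_j,z_j'$ be the orbits of $(x,u(x))$ and $(x',u(x'))$. We must show that $d(u(x),u(x'))\to0$ as $h\to\infty$.

We first claim that the empirical measure of $(z_j)_{j\in\mathcal W}$ tends to $m_u$. Let $\mu$ be a limit point; it is an invariant measure on $U$. By \eqref{no rise}, an optimal family for $\mathcal V_h$ on $\mathcal W$ consists of at most one interval, which is a fall. Using \eqref{no rise} again,
\[
\mathcal V_h\leq S_{-n-N}-S_{-n}+h.
\]
Fix $h_1\geq h_0$ and $D\in\NN$. Combine this bound with Lemma~\ref{variation}(1) and with \eqref{V lower} for $\mathcal V_{h_1}$. Dividing by $N$ and noting that $h^3/N\to0$, we get
\[
\frac1D\int|S_D|\,d\mu-\frac{h_1}D\leq-\int S_1\,d\mu+\frac{C_2}{h_1}.
\]
Let $D\to\infty$ and then $h_1\to\infty$. Writing $\la=\lim_D S_D/D$, we obtain $\int|\la|\,d\mu\leq-\int\la\,d\mu$. Thus no positive proportion of the ergodic components of $\mu$ can have positive exponent. As $u$ is a simple attractor, $\mu=m_u$, as claimed.

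The same holds for $(z'_j)$. So every limit of the empirical measures of the pairs $(z_j,z_j')$ has both marginals equal to $m_u$. Since $d(x,x')\to0$, it is carried by pairs in a common fibre, and hence by the diagonal. Let $\de_j$ be the distance between the fibre coordinates of $z_j$ and $z_j'$. For each fixed $\ep>0$, we conclude that $\de_j<\ep$ for all but $o(N)$ times in $\mathcal W$.

The average increment of the profile of $(x,u(x))$ over $\mathcal W$ tends to a limit that is at most $-\la_0$. By Pliss's lemma there is $\theta>0$, depending only on $\la_0$ and $b$, such that at least $\theta N$ times $i\in\mathcal W$ satisfy
\[
S_j-S_i\leq-\la_0(j-i)/2\qquad(i\leq j\leq-n).
\]
Choose such an $i$ with $i\leq-n-\theta N/2$ and $\de_i<\ep$. For every $j$,
\[
\de_{j+1}\leq e^{S_{j+1}-S_j+C\de_j}\de_j+Cr.
\]
Let $i\leq j\leq-n$. Provided that $C\sum_{i\leq l<j}\de_l\leq1$, this inequality and \eqref{no rise} give
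\[
\de_j\leq3\ep\,e^{-\la_0(j-i)/2}+CNre^h.
\]
If $\ep$ is a small enough constant and $h$ is large, then this bound keeps the sum below the required level. So it holds up to $j=-n$, and $\de_{-n}\leq e^{-cN}$. Finally, $\de_0\leq e^{Cn}(\de_{-n}+r)\to0$, because $N=n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typical thm}]
Suppose that, for some ball $B$, the set $R(B)$ is the union of disjoint non-empty compact sets $R_0$ and $R_1$. Both $E_0=B\cap u^{-1}R_0$ and $E_1=B\cap u^{-1}R_1$ have positive measure, and they cover almost all of $B$. Call a closed cube in $B$ \emph{balanced} if $E_1$ occupies exactly half of it.

Sliding a small cube from a density point of $E_0$ to one of $E_1$ produces a balanced cube. Every balanced cube contains a balanced cube of half the side. Indeed, $E_1$ occupies at most half of one of its $2^\nu$ dyadic subcubes and at least half of another, and we may slide between them. We obtain a nested sequence of balanced cubes, shrinking to a point $x_0$.

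For every small $r$, the ball $B(x_0,r)$ contains one of these cubes with side at least $r/4$. So $E_0$ and $E_1$ each occupy at least $cr^\nu$ of this ball. The sets $G$ of Proposition~\ref{nearly constant} then eventually meet both $E_0$ and $E_1$. Hence $\diam u(G)\geq\dist(R_0,R_1)>0$, a contradiction.
\end{proof}

\section{The structure of the attractor}

\subsection{Proof of Theorem \ref{structure thm}}

\begin{proof}[Proof of Theorem \ref{structure thm}]
We first show that $U$ is minimal. Suppose that $Z$ is a non-empty compact invariant proper subset of $U$. As $m_u$ is ergodic with support $U$, we have $m_u(Z)=0$. So all invariant measures on $Z$ have fibre exponent at least $\la_0$. Hence, for some $n$, we have $\del F^{-n}\leq1/2$ on a neighbourhood of $Z$.

Let $z'\in Z$ and let $z$ be within a small distance $\ep$ of $z'$. Under iteration of $F^{-n}$, the distance between their base coordinates is constant. The distances between their fibre coordinates satisfy $\de_{j+1}\leq\de_j/2+C\ep$. So the orbit of $z$ stays in the neighbourhood, and $\del F^{-jn}(z)\leq2^{-j}$ for all $j$. This holds for a set of $z$ of positive $m_u$-measure, contradicting the sign of the exponent of $m_u$.

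Every fibre $U_x$ is compact and connected. If one fibre is the whole circle, then so are the fibres over a dense orbit, and (3) holds. Otherwise each $U_x$ is an oriented arc $[a(x),b(x)]$, possibly degenerate, and $a$ and $b$ are invariant graphs. By ergodicity, either $a=b$ almost everywhere or $a\neq b$ almost everywhere.

In the first case, $m_u$ is the only invariant measure on $U$, so $\del F^n\leq1/2$ on $U$ for some $n$. Then $\sup_x|U_x|\leq\frac12\sup_x|U_x|$, and $U$ is the graph of a continuous function. This graph is uniformly attracting and the base map is an isometry. So it is $C^r$ by the $C^r$ section theorem \cite{HPS}, and (1) holds.

In the second case, the upper semicontinuous map $x\mapsto U_x$ is continuous at a residual set of points, and $a$ is continuous at these points. By minimality, $U$ is the closure of the graph of $a$. So $U_x=\{a(x)\}$ at each such point, and (2) holds.
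\end{proof}

\subsection{Proof of Corollaries \ref{herman cor} and \ref{schrodinger cor}}

\begin{proof}[Proof of Corollary \ref{herman cor}]
In both cases $u$ is a simple attractor with no jumps, by Remark~\ref{examples} and Theorems \ref{analytic thm} and \ref{typical thm}. The first alternative of Theorem~\ref{structure thm} is excluded. In case (b) this is the hypothesis. In case (a) it would give uniform exponential growth along a continuous line field, and so uniform hyperbolicity. Therefore $U$ has positive volume. The closure of the graph of $u$ contains $U$, so the graph has box dimension $\nu+1$.

The measure $m_u$ projects to $m$, so its lower pointwise dimension is at least $\nu$. It has zero entropy and exactly $\nu$ zero Lyapunov exponents. For an ergodic measure of zero entropy of a $C^2$ diffeomorphism, the upper pointwise dimension is at most the number of zero exponents \cite[Theorems C$'$ and F]{LY}. So the pointwise dimension is $\nu$.

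In case (a), suppose that $F$ is not minimal. Then $U$ is a pinched strip. Its two boundary graphs carry distinct ergodic measures, which must be $m_u$ and $m_s$. Every minimal set carries one of these measures, and so equals $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{schrodinger cor}]
We use three classical facts \cite{Johnson86,DS}. The cocycle is uniformly hyperbolic exactly when $E\notin\Sigma$. The fibred rotation number of $F_E$, with the projective line identified with $\RR/\ZZ$, is $\pm\mathcal N(E)$ modulo $1$. As $E'$ moves through a gap, the continuous graphs $u_{E'}$ and $s_{E'}$ move continuously and monotonically in opposite directions, and never meet. By the first fact, Corollary~\ref{herman cor} applies to $F_E$.

(1) For $E'$ in the gap, $u_{E'}$ and $s_{E'}$ bound two closed $F_{E'}$-invariant strips. As $E'\to E$, one of these two families of strips decreases. Its intersection is a non-empty compact proper subset of the torus that $F_E$ maps into itself. So $F_E$ is not minimal.

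(2) Suppose that $U$ is a pinched strip. Its complement is open and has open arcs as fibres. A partition of unity therefore gives a continuous section $w$ that avoids $U$. Let $k$ be its degree, and lift $w$ and $F_E$ to $\RR^2$. The lift of $U$ is the disjoint union of closed sets $U^j$, $j\in\ZZ$, where $U^j$ lies between $w+j$ and $w+j+1$ and has connected fibres. The lift of $F_E$ maps the fibre of $U^0$ over $x$ onto a fibre of some $U^{j(x)}$. The integer $j(x)$ is locally constant, and hence equals a constant $j$. So the fibre coordinate of an orbit in $U^0$ is $n(k\al+j)+O(1)$ at time $n$. Thus $\mathcal N(E)\in\ZZ+\al\ZZ$.

For the Harper map, $L(E)\geq\log\la>0$ \cite{Herman}. For $\la>1$ and every irrational $\al$, each $E\in\Sigma$ with $\mathcal N(E)\in\ZZ+\al\ZZ$ is an end-point of a gap \cite{AYZ}. So (1) and (2) cover the whole spectrum.
\end{proof}

\begin{Rem}
Several questions remain open. We do not know whether the conclusion of Theorem~\ref{typical thm} holds for \emph{every} real-analytic nonlinear system. The obstruction is that the iterates of a nonlinear fibre map do not extend holomorphically to a fixed strip. Nor do we treat attractors whose closure carries a neutral measure or a second attracting measure. Finally, for a general analytic potential, Corollary~\ref{schrodinger cor} does not decide whether $F_E$ is minimal at the countably many energies that correspond to collapsed gaps.
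\end{Rem}

\begin{thebibliography}{99}

\bibitem{AJ} V.~Anagnostopoulou and T.~J\"ager, \emph{Nonautonomous saddle-node bifurcations: random and deterministic forcing}, J. Differential Equations 253 (2012).

\bibitem{AJS} A.~Avila, S.~Jitomirskaya and C.~Sadel, \emph{Complex one-frequency cocycles}, J. Eur. Math. Soc. 16 (2014).

\bibitem{AK} A.~Avila and R.~Krikorian, \emph{Monotonic cocycles}, Invent. Math. 202 (2015).

\bibitem{AYZ} A.~Avila, J.~You and Q.~Zhou, \emph{Dry Ten Martini Problem in the non-critical case}, arXiv:2306.16254.

\bibitem{Bedford} T.~Bedford, \emph{The box dimension of self-affine graphs and repellers}, Nonlinearity 2 (1989).

\bibitem{BCJL} F.~B\'eguin, S.~Crovisier, T.~J\"ager and F.~Le Roux, \emph{Denjoy constructions for fibered homeomorphisms of the torus}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{Bj05} K.~Bjerkl\"ov, \emph{Positive Lyapunov exponent and minimality for a class of one-dimensional quasi-periodic Schr\"odinger equations}, Ergodic Theory Dynam. Systems 25 (2005).

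\bibitem{Bj07} K.~Bjerkl\"ov, \emph{Dynamics of the quasi-periodic Schr\"odinger cocycle at the lowest energy in the spectrum}, Comm. Math. Phys. 272 (2007).

\bibitem{Bj15} K.~Bjerkl\"ov, \emph{The dynamics of a class of quasi-periodic Schr\"odinger cocycles}, Ann. Henri Poincar\'e 16 (2015).

\bibitem{BGour} J.~Bochi and N.~Gourmelon, \emph{Some characterizations of domination}, Math. Z. 263 (2009).

\bibitem{BBM} J.~Bourgain, H.~Brezis and P.~Mironescu, \emph{Lifting in Sobolev spaces}, J. Anal. Math. 80 (2000).

\bibitem{BGold} J.~Bourgain and M.~Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. 152 (2000).

\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. 108 (2002).

\bibitem{DS} F.~Delyon and B.~Souillard, \emph{The rotation number for finite difference operators and its properties}, Comm. Math. Phys. 89 (1983).

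\bibitem{DGO} M.~Ding, C.~Grebogi and E.~Ott, \emph{Dimensions of strange nonchaotic attractors}, Phys. Lett. A 137 (1989).

\bibitem{FGJ} G.~Fuhrmann, M.~Gr\"oger and T.~J\"ager, \emph{Non-smooth saddle-node bifurcations II: dimensions of strange attractors}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{Furman} A.~Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).

\bibitem{GS} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).

\bibitem{GOPY} C.~Grebogi, E.~Ott, S.~Pelikan and J.~A.~Yorke, \emph{Strange attractors that are not chaotic}, Phys. D 13 (1984).

\bibitem{GJ} M.~Gr\"oger and T.~J\"ager, \emph{Dimensions of attractors in pinched skew products}, Comm. Math. Phys. 320 (2013).

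\bibitem{HNW} D.~Hadjiloucas, M.~Nicol and C.~Walkden, \emph{Regularity of invariant graphs over hyperbolic systems}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{Herman} M.~R.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983).

\bibitem{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HSY} B.~R.~Hunt, T.~Sauer and J.~A.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{J07} T.~J\"ager, \emph{On the structure of strange non-chaotic attractors in pinched skew products}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem{J09} T.~J\"ager, \emph{Strange non-chaotic attractors in quasiperiodically forced circle maps}, Comm. Math. Phys. 289 (2009).

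\bibitem{Johnson82} R.~Johnson, \emph{The recurrent Hill's equation}, J. Differential Equations 46 (1982).

\bibitem{Johnson86} R.~Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations 61 (1986).

\bibitem{Kudryashov} Yu.~G.~Kudryashov, \emph{Bony attractors}, Funct. Anal. Appl. 44 (2010).

\bibitem{LY} F.~Ledrappier and L.-S.~Young, \emph{The metric entropy of diffeomorphisms. Part II}, Ann. of Math. 122 (1985).

\bibitem{LPTX} J.~Li, W.~Pan, Y.~Tong and D.~Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.

\bibitem{Loch} R.~{\L}ochowski, \emph{On a generalisation of the Hahn--Jordan decomposition for real c\`adl\`ag functions}, Colloq. Math. 132 (2013).

\bibitem{RenShen} H.~Ren and W.~Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. 226 (2021).

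\bibitem{Stark} J.~Stark, \emph{Regularity of invariant graphs for forced systems}, Ergodic Theory Dynam. Systems 19 (1999).

\bibitem{Tsujii} M.~Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).

\bibitem{WW} C.~P.~Walkden and T.~Withers, \emph{Invariant graphs of a family of non-uniformly expanding skew products over Markov maps}, arXiv:1701.06320.

\bibitem{Young} L.-S.~Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems 17 (1997).

\end{thebibliography}

\end{document}
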